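\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ombar}{\overline{\Omega}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lie}{\operatorname{Lie}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Solution of the Mergelyan and Gleason problems]{Solution of the Mergelyan and Gleason problems on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Mergelyan approximation problem and the Gleason problem on every smoothly bounded pseudoconvex domain of finite type in $\C^n$. The idea is to replace multiplication by a cut-off function with an operator that preserves holomorphic functions up to a very smooth error, which the $L^2$ theory then removes. No sup-norm estimate for $\dbar$ is used; such estimates fail in this generality. The symbol of the operator is built along the steps of Kohn's multiplier algorithm. We prove that this algorithm, for $(0,1)$ forms, terminates at every point of finite type of a $C^\infty$ pseudoconvex boundary.
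\end{abstract}
\maketitle

\tableofcontents

\setlength{\parskip}{0.5em}

\section{Introduction}

In a recent preprint \cite{Du}, Du showed that on a smoothly bounded pseudoconvex domain $\Omega$ of finite type, the equation $\dbar u=\omega$ can fail to have a bounded solution for bounded $\omega$. This closes the usual route to two classical questions. The Mergelyan problem asks whether a function that is holomorphic on $\Omega$ and continuous on $\Ombar$ is a uniform limit of functions holomorphic near $\Ombar$. The Gleason problem asks whether the bounded holomorphic functions that vanish at a point $a\in\Omega$ form an ideal generated by the coordinate functions centered at $a$. Both are easy near a single boundary point. The traditional way to globalize is to patch with cut-off functions, and then to solve $\dbar$ with sup-norm bounds. In this paper we answer both questions affirmatively, for all domains of finite type in all dimensions.

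Our approach shares a device with the work of Hsiao and Yung \cite{HY}, who obtained an $L^p$ theory for the Kohn Laplacian on strongly pseudoconvex CR 3-manifolds from an $L^2$ hypothesis alone. They solve the tangential Cauchy--Riemann equation to infinite order by a telescoping power series, and sum the series by Borel's method. This gives an explicit operator whose failure to be holomorphic is smooth, so that the $L^2$ theory removes the error at no cost in the finer norms \cite[Section 8]{HY}. They also treat a remainder that is only slightly smoothing, by iterating it until it maps $L^p$ into $L^\infty$ \cite[Section 11]{HY}. We take similar steps for multiplication by a cut-off function $\chi$, in place of the Szeg\H{o} projection. The outcome is an operator $T$ that preserves holomorphic functions, such that $Tf-\chi f$ is H\"older continuous whenever $f$ is bounded.

Several other ingredients are classical. Complex tangential derivatives of a holomorphic function cost only half as much as normal ones; see Stein \cite{St}. Operators on holomorphic functions are described by symbols near the conormal bundle, as in Sj\"ostrand \cite{Sj}. The projectivized conormal bundle is totally real where the Levi form is non-degenerate, by Webster \cite{We}. Functions on a totally real manifold have almost holomorphic extensions, as in H\"ormander and Wermer \cite{HW}. The use of operators $T$ with $T-\chi$ compact goes back to the tight algebras of Cole and Gamelin \cite{CG}. What is new here is a way to construct the symbol across the weakly pseudoconvex points. We let it depend on the frequency, and glue it from pieces living at different scales, one for each step of Kohn's algorithm \cite{Ko}.

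A second difficulty is that we need this algorithm to terminate. For real-analytic boundaries that is a theorem of Kohn \cite{Ko} and Diederich and Forn{\ae}ss \cite{DF78}; see also Nicoara \cite{Ni}. For $C^\infty$ boundaries of finite type it is known as Kohn's conjecture, and we are not aware of an earlier proof. The obstacle is that an ideal of smooth germs is not determined by its zero set. We use approximate zeros instead, which define a point over Robinson's field of asymptotic numbers \cite{LR}. At that point we run a formal version of the geometric argument of \cite{DF78}. Formal orbits were also used by Zaitsev \cite{Za} in his work on global regularity. Our proof is not effective, and it relies on Catlin's work through an estimate of Cho \cite{Cho92}. So it is not a new proof of subellipticity.

Here is a plan of the paper. Section~\ref{sect:def} fixes notation and lists the results we quote. Section~\ref{sect:problems} reviews the two problems, and Section~\ref{sect:result} states our theorems. Section~\ref{sect:symbols} introduces the symbols, which are illustrated in Section~\ref{sect:eg}. In Sections~\ref{sect:cutoff}, \ref{sect:flat} and \ref{sect:ideal} we reduce the two problems, in turn, to the operator $T$, to its symbol, and to Kohn's algorithm. Section~\ref{sect:kohn} proves that the algorithm terminates.

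\section{Some notation and facts about domains of finite type} \label{sect:def}

Throughout, $\Omega\subset\C^n$, $n\geq2$, is a bounded pseudoconvex domain with $C^\infty$ boundary $b\Omega$. We assume that it is of finite type in the sense of D'Angelo \cite{DA}: at each point of $b\Omega$, the order of contact of complex curves with $b\Omega$ is bounded. This holds whenever $b\Omega$ is real-analytic \cite{DF78,DA}. Let $\rho$ be a smooth defining function, and let $\delta$ be the distance to $b\Omega$. We write $\nabla^k$ for the array of all real derivatives of order $k$, and $\mathbb{D}$ for the unit disc.

Let $H^\infty(\Omega)$ be the algebra of bounded holomorphic functions. Let $A(\Omega)$ and $A^\infty(\Omega)$ consist of the holomorphic functions in $C(\Ombar)$ and $C^\infty(\Ombar)$ respectively. Let $\cO(\Ombar)$ consist of the functions holomorphic in some neighborhood of $\Ombar$.

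Write $\cL_\rho(v)=\sum\rho_{x_j\bar x_k}v_j\bar v_k$. Comparing $x$ with the nearest boundary point, we see from pseudoconvexity that
\begin{equation} \label{eq:levi}
\cL_\rho(v)\geq-C_0|v|\,\big(|\partial\rho(v)|+|\rho|\,|v|\big)
\end{equation}
at all points $x$ near $b\Omega$, for all $v\in\C^n$. Finite type enters only through the following three facts.

\begin{enumerate}[(F1)]
\item (Catlin \cite{Ca87}, Kohn--Nirenberg \cite{KN}.) For every $m\geq0$, the canonical solution operator $S$ of $\dbar$ maps the $\dbar$-closed $(0,1)$ forms in the Sobolev space $W^m(\Omega)$ boundedly into $W^m(\Omega)$. Hence the Bergman projection $u\mapsto u-S\dbar u$ maps $C^\infty(\Ombar)$ into $A^\infty(\Omega)$. In particular, $A^\infty(\Omega)$ is dense in the space of holomorphic $L^2$ functions.
\item (Catlin \cite{Ca84}.) For every $M$ there is a smooth function $\lambda$ near $b\Omega$ with $0\leq\lambda\leq1$ and $\cL_\lambda(v)\geq M|v|^2$.
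\item (Cho \cite{Cho92}.) For $p\in b\Omega$ there are $C,\varepsilon_0>0$ such that every holomorphic map $\Gamma\colon\mathbb{D}\to\Omega$ with $\Gamma(0)$ near $p$ satisfies $|\Gamma'(0)|\leq C\delta(\Gamma(0))^{\varepsilon_0}$. This needs pseudoconvexity only near $p$, and finite type only at $p$.
\end{enumerate}

Given $p\in b\Omega$, we choose unitary coordinates $x=(z,w)\in\C^{n-1}\times\C$ in which $\partial\rho(p)$ is a positive multiple of $dw$, and we put $e=(0,\dots,0,1)$. Neighborhoods $U$ of $p$ are always so small that $\re\rho_w$ has a positive lower bound near $\overline U$. There we set
$$
\xi_j=\frac{\rho_{z_j}}{\rho_w},\qquad \vartheta=\frac{\partial\rho}{\rho_w}=dw+\sum_{j=1}^{n-1}\xi_j\,dz_j,
$$
so that
\begin{equation} \label{eq:ddbar}
\dbar\partial\rho=\dbar\rho_w\wedge\vartheta+\rho_w\sum_j\dbar\xi_j\wedge dz_j.
\end{equation}
Thus a $(1,0)$ vector $v\in\ker\vartheta$ lies in the null space of the Levi form exactly when $\bar v\xi_j=0$ for all $j$. For smooth functions $G_1,\dots,G_n$ we abbreviate
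$$
\det(G_1,\dots,G_n)=\det\big(\partial G_i/\partial\bar x_k\big).
$$

\section{The problems of Mergelyan and Gleason} \label{sect:problems}

The density of $\cO(\Ombar)$ in $A(\Omega)$ was proved for strongly pseudoconvex domains by Henkin, Kerzman and Lieb; see the survey \cite{FFW}. It can fail on smooth pseudoconvex domains of infinite type \cite{DF77}. Forn{\ae}ss and Nagel \cite{FN} obtained it when there is a holomorphic vector field transverse to the boundary near the weakly pseudoconvex points, which covers real-analytic boundaries in $\C^2$; see also \cite{BR}. Cho \cite{Cho98} proved approximation theorems on domains of finite type in those norms in which $\dbar$ can be estimated. For the sup-norm, such estimates are known in special cases, for example in $\C^2$ \cite{FK} and on convex domains \cite{DFF}.

Gleason's question \cite{Gl} was answered by Leibenzon for the ball (see \cite[Section 6.6]{Ru}). It was later answered for strongly pseudoconvex domains \cite{KeN,Ov}, for pseudoconvex domains in $\C^2$ with real-analytic boundary \cite{FO} or of finite type \cite{No}, and for linearly convex domains \cite{LW}. There are counterexamples with non-smooth boundary \cite{BF}. To our knowledge, both problems were open for $n\geq3$, even for real-analytic boundaries.

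Approximation of smooth functions is much easier. The next lemma is known (see \cite{Si,Cho98}), and we recall its proof.

\begin{lem} \label{lem:smooth}
$\Ombar$ has a basis of pseudoconvex neighborhoods, and every $f\in A^\infty(\Omega)$ is a uniform limit on $\Ombar$ of functions in $\cO(\Ombar)$.
\end{lem}

\begin{proof}
Take $\lambda$ from (F2) with $M>C_0^2/4+2C_0$. For small $\varepsilon>0$, let $\Omega_\varepsilon\supset\Ombar$ be the domain bounded by the zero set of $\rho_\varepsilon=\rho+\varepsilon(e^\lambda-3)$. On this set $\rho\simeq\varepsilon$ and $\rho\leq2\varepsilon$, and a complex tangent vector $v$ satisfies $\partial\rho(v)=-\varepsilon e^\lambda\partial\lambda(v)$. By (\ref{eq:levi}),
$$
\cL_{\rho_\varepsilon}(v)\geq\varepsilon e^\lambda\big(M|v|^2+|\partial\lambda(v)|^2-C_0|v||\partial\lambda(v)|-2C_0|v|^2\big)\geq0 .
$$
So $\Omega_\varepsilon$ is pseudoconvex. Extend $f$ to a smooth function on $\C^n$. Then $\dbar f=O(\varepsilon^N)$ on $\Omega_\varepsilon$ for every $N$. H\"ormander's theorem gives $u$ with $\dbar u=\dbar f$ and $\|u\|_{L^2(\Omega_\varepsilon)}=O(\varepsilon^N)$. Interior estimates on balls of radius $\simeq\varepsilon$ give $|u|\lesssim\varepsilon^{-n}\|u\|_{L^2}+\varepsilon\sup|\dbar u|$ on $\Ombar$. Hence the holomorphic functions $f-u$ tend to $f$ uniformly on $\Ombar$.
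\end{proof}

\section{Statement of main results} \label{sect:result}

Let $\Omega$ be as in Section~\ref{sect:def}.

\begin{thm} \label{thm:merg}
Every $f\in A(\Omega)$ is a uniform limit on $\Ombar$ of functions in $\cO(\Ombar)$. Moreover, there is a constant $C$ such that every $f\in H^\infty(\Omega)$ is a pointwise limit on $\Omega$ of functions $f_\nu\in\cO(\Ombar)$ with $\sup_\Omega|f_\nu|\leq C\sup_\Omega|f|$.
\end{thm}

\begin{thm} \label{thm:gleason}
Let $X$ be $A(\Omega)$ or $H^\infty(\Omega)$, and let $a\in\Omega$. For every $f\in X$ there are $f_1,\dots,f_n\in X$ with
$$
f(x)-f(a)=\sum_{j=1}^n(x_j-a_j)f_j(x).
$$
\end{thm}

To state the third result, fix $p\in b\Omega$, and work in the ring of germs at $p$ of smooth complex-valued functions on $\C^n$. We call an ideal $I$ of this ring \emph{Kohn-closed} if it has the following properties:
\begin{enumerate}[(K1)]
\item $\rho\in I$;
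\item if $g\in I$ and $|h|^m\leq|g|$ near $p$ for some positive integer $m$, then $h\in I$;
\item if each of $G_2,\dots,G_n$ belongs to $I\cup\{\xi_1,\dots,\xi_{n-1}\}$, then $\det(\rho,G_2,\dots,G_n)\in I$.
\end{enumerate}
By (K2), such an ideal is stable under conjugation, and so under taking real and imaginary parts.

\begin{thm} \label{thm:kohn}
Every Kohn-closed ideal contains $1$. In particular, Kohn's algorithm for $(0,1)$ forms terminates at $p$.
\end{thm}

Let us explain the second sentence. Kohn \cite{Ko} defines ideals $I_1\subset I_2\subset\cdots$, starting from $I_0=(\rho)$. To obtain $I_{k+1}$, one adjoins to $I_k$ the coefficients of the forms
$$
\partial f_1\wedge\dots\wedge\partial f_j\wedge\partial\rho\wedge\dbar\rho\wedge(\partial\dbar\rho)^{n-1-j},\qquad f_1,\dots,f_j\in I_k,\quad0\leq j\leq n-1,
$$
and takes the radical in the sense of (K2). The algorithm is said to terminate if some $I_k$ contains $1$. Conjugate the above form, and expand it by (\ref{eq:ddbar}) in the frame $\vartheta,dz_1,\dots,dz_{n-1}$. Up to units, its non-zero coefficients are the functions $\det(\rho,\bar f_1,\dots,\bar f_j,\xi_{i_1},\dots,\xi_{i_{n-1-j}})$. So $\bigcup_kI_k$ is Kohn-closed, and the first sentence applies to it.

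The proof of Theorem~\ref{thm:kohn} uses only (\ref{eq:levi}) near $p$ and (F3). It therefore applies at any point of finite type of a smooth pseudoconvex hypersurface.

\section{A class of symbols} \label{sect:symbols}

Fix $p\in b\Omega$ and a neighborhood $U$ of $p$. All objects in this section depend on a parameter $r\in(0,1)$, which we suppress. No regularity in $r$ is required.

A \emph{symbol} on $U$ is a formal power series $\sigma=\sum_\alpha\sigma_\alpha(x)y^\alpha$ in $y=(y_1,\dots,y_{n-1})$, with coefficients in $C^\infty(U)$. It is \emph{moderate} if there is an exponent $A\geq1$ such that
$$
\sup_U|\nabla^k\sigma_\alpha|\leq C_{k,\alpha}\,r^{-A(k+|\alpha|+1)}\qquad\text{for all }k,\alpha.
$$
It is \emph{negligible} on a family of sets $E_r\subset U$ if $\sup_{E_r}|\nabla^k\sigma_\alpha|=O(r^N)$ as $r\to0$, for all $k$, $\alpha$ and $N$. Moderate symbols form an algebra, in which those negligible on $E_r$ form an ideal. Functions are symbols that do not involve $y$. A \emph{moderate function} will always be defined, with the above bounds, on all of $\C^n$.

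We extend $\dbar$ to symbols as the derivation
$$
\cD=\dbar_x-\sum_j\dbar\xi_j\,\frac{\partial}{\partial y_j}.
$$
A \emph{lift} of a moderate function $\phi$ is a moderate symbol $\sigma$ with the following two properties:
\begin{enumerate}[(L1)]
\item $\sup_U|\sigma_0-\phi|=O(r)$;
\item for each $r$, we have $\sigma=\phi$ on every open subset of $U$ on which $\phi$ is constant.
\end{enumerate}
A symbol $\sigma$ is \emph{flat} on $E_r$ if $\cD\sigma$ is negligible on $E_r$. The following lemma is our source of flat lifts.

\begin{lem} \label{lem:telescope}
Let $G_1,\dots,G_n$ be smooth near $\overline U$ and independent of $r$. Let $\Sigma\subset\{1,\dots,n\}$, and suppose that the $G_i$ with $i\notin\Sigma$ are distinct members of the list $\xi_1,\dots,\xi_{n-1}$. Put
$$
\Delta=\det(G_1,\dots,G_n),\qquad g=\sum_{i\in\Sigma}|G_i|^2 .
$$
Then for every moderate function $\phi$ there are $B\geq1$ and a lift of $\phi$ that is flat on $\{|\Delta|\geq r,\ g\leq r^{2B}\}$.
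\end{lem}

\begin{proof}
Where $\Delta\neq0$, let $\Lbar_1,\dots,\Lbar_n$ be the $(0,1)$ vector fields with $\Lbar_iG_k=\delta_{ik}$. They commute, because $[\Lbar_i,\Lbar_k]$ is of type $(0,1)$ and annihilates $G_1,\dots,G_n$. Each is $\Delta^{-1}$ times a smooth field. So if $\phi$ has exponent $A$, and $A_1=A+2$, then
$$
|\nabla^k\Lbar^\beta\phi|\lesssim r^{-A_1(k+|\beta|+1)}\qquad\text{where }|\Delta|\geq r/2.
$$
Put $\hat G_i=G_i$ for $i\in\Sigma$. If $i\notin\Sigma$ and $G_i=\xi_j$, put $\hat G_i=-y_j$. In both cases $\cD\hat G_i=\dbar G_i$. Write $|\beta|_\Sigma=\sum_{i\in\Sigma}\beta_i$, and define the symbols
$$
u_j=\sum_{|\beta|_\Sigma=j}\frac{(-\hat G)^\beta}{\beta!}\,\Lbar^\beta\phi,\qquad j\geq0.
$$
Each coefficient of $u_j$ is a finite sum. Since $\dbar u=\sum_i(\Lbar_iu)\,\dbar G_i$ for functions $u$, the terms telescope:
\begin{equation} \label{eq:telescope}
\cD(u_0+\dots+u_J)=\sum_{i\in\Sigma}\dbar G_i\sum_{|\beta|_\Sigma=J}\frac{(-\hat G)^\beta}{\beta!}\,\Lbar_i\Lbar^\beta\phi .
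\end{equation}

Let $B=2A_1+1$. Choose a cut-off function $\kappa$ supported in $\{|\Delta|\geq r/2,\ g\leq2r^{2B}\}$ and equal to $1$ near $\{|\Delta|\geq r,\ g\leq r^{2B}\}$, with $|\nabla^k\kappa|\lesssim r^{-2Bk}$. Put $v_0=\kappa(u_0-\phi)$, and $v_j=\kappa u_j$ for $j\geq1$. On the support of $\kappa$ we have $|G_i|\leq2r^B$ for $i\in\Sigma$. Hence
$$
|\nabla^k(v_j)_\alpha|\lesssim r^{Bj-2Bk-A_1(k+|\alpha|+j+1)}\leq r^{j-A_2(k+|\alpha|+1)},\qquad A_2=2B+A_1 .
$$
The first bound also shows that $(v_j)_0=O(r)$ for $j\geq1$, while $(v_0)_0=0$.

Now we sum by Borel's method. Let $\sigma=\phi+\sum_{j:\,r<r_j}v_j$, where $r_j\downarrow0$. If $r_j$ decreases fast enough, then for all $J$, $k$, $\alpha$,
\begin{equation} \label{eq:borel}
\big|\nabla^k\big(\sigma-\phi-v_0-\dots-v_J\big)_\alpha\big|\lesssim r^{J-A_2(k+|\alpha|+1)} .
\end{equation}
So $\sigma$ is moderate, and taking $J\geq A_2+1$ gives (L1). Property (L2) holds because $v_j$ involves only derivatives of $\phi$. Finally, where $\kappa=1$, (\ref{eq:telescope}) and (\ref{eq:borel}) give $|\nabla^k(\cD\sigma)_\alpha|\lesssim r^{J-A_2(k+|\alpha|+2)}$ for every $J$. This is the asserted flatness.
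\end{proof}

\section{A model case} \label{sect:eg}

One should think of $y_j$ as the operator $(\partial_{z_j}-\xi_j\partial_w)\partial_w^{-1}$, which has order $-1/2$ on holomorphic functions. Then $\cD$ records what happens when $\dbar$ is applied to the result. For example, let $\rho=2\re w+|z|^2$, so that $\xi_j=\bar z_j$. The symbol $\bar z_j+y_j$ is annihilated by $\cD$, and it stands for $\partial_{z_j}\partial_w^{-1}$. This operator preserves holomorphic functions, and to leading order it is multiplication by $\bar z_j$.

At any strongly pseudoconvex point, $\det(\rho,\xi_1,\dots,\xi_{n-1})\neq0$. Lemma~\ref{lem:telescope} with $\Sigma=\{1\}$ then gives lifts that are flat on the whole boundary near that point.

Next let $\rho=2\re w+|z|^4$ in $\C^2$. Here $\det(\rho,\xi_1)=-4|z|^2$, so the same construction works only where $|z|$ exceeds a power of $r$. But $\det(\rho,\bar z)=-1$. Thus the lemma, with $\Sigma=\{1,2\}$, gives a second lift that is flat where $|z|$ is less than a power of $r$. In Section~\ref{sect:ideal} we glue such lifts. The passage from $|z|^2$ to $\bar z$ to $1$ is a run of Kohn's algorithm.

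\section{Reduction to a holomorphic cut-off operator} \label{sect:cutoff}

For a function $f$ on an open subset of $\Omega$ and $s\geq0$, put $\|f\|_{(s)}=\sup\delta^s|f|$. We will prove the following in the next section.

\begin{prop} \label{prop:T}
Let $V\subset\C^n$ be open and $\chi\in C_c^\infty(V)$. There are constants $\gamma\in(0,1)$ and $C$, and a linear operator $T$, with the following properties. The operator takes holomorphic functions $f$ on $\Omega\cap V$ with $\|f\|_{(n)}<\infty$ to holomorphic functions on $\Omega$, and $Rf:=Tf-\chi f$ satisfies
\begin{enumerate}[(a)]
\item $\|Rf\|_{C^\gamma(\Ombar)}\leq C\|f\|_{(0)}$;
\item $\|Rf\|_{(s')}\leq C\|f\|_{(s)}$ for $0\leq s\leq n$, where $s'=\max(s-\gamma/2,0)$.
\end{enumerate}
In addition:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item if $f$ is bounded, then $Tf$ is a pointwise limit of functions in $A^\infty(\Omega)$ bounded by $C\|f\|_{(0)}$; if $f$ is also uniformly continuous, the convergence is uniform.
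\end{enumerate}
\end{prop}

Assuming this, we can prove the first two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:merg}]
Take $V=\C^n$ and $\chi=1$ on $\Ombar$. Then $R=T-1$ preserves holomorphic functions, and by (a) it maps $H^\infty(\Omega)$ into $A(\Omega)$. Let $\cB$ be the uniform closure of $A^\infty(\Omega)$. By (c), $1+R$ maps $A(\Omega)$ into $\cB$. In particular $R\cB\subset\cB$. For $f\in A(\Omega)$ and any $N$,
\begin{equation} \label{eq:iterate}
f-(-R)^Nf=(1+R)\sum_{j=0}^{N-1}(-R)^jf\in\cB .
\end{equation}
By (F1) there are $f_\nu\in A^\infty(\Omega)$ with $f_\nu\to f$ in $L^2(\Omega)$. The mean value property gives $\|f_\nu-f\|_{(n)}\to0$. If $N\geq2n/\gamma$, then $N$ applications of (b) show that $R^Nf_\nu\to R^Nf$ uniformly. So $R^Nf\in\cB$, and (\ref{eq:iterate}) gives $f\in\cB$. Together with Lemma~\ref{lem:smooth}, this proves the first assertion.

For $f\in H^\infty(\Omega)$, write $f=Tf-Rf$. Apply (c) and Lemma~\ref{lem:smooth} to $Tf$, and apply the first assertion to $Rf\in A(\Omega)$. This proves the second assertion.
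\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gleason}]
Choose $\psi\in C_c^\infty(\C^n\setminus\{a\})$ equal to $1$ near $b\Omega$. Let $T_j$ and $R_j$ be the operators of Proposition~\ref{prop:T} for $V=\C^n$ and
$$
\chi_j=\psi\,\frac{\bar x_j-\bar a_j}{|x-a|^2}.
$$
By (a), each $T_j$ is bounded on $X$. Put $Qf=\sum_j(x_j-a_j)T_jf$. Then
$$
Qf-f=(\psi-1)f+\sum_j(x_j-a_j)R_jf ,
$$
and $\psi-1$ has compact support in $\Omega$. So $Q-1$ maps $X$ boundedly into a H\"older space on $\Ombar$. It is therefore a compact operator on $X$, with values in $A(\Omega)$. Consequently $QX$ is closed and of finite codimension in $X$.

The subspace $Y=\C+\sum_j(x_j-a_j)X$ contains $QX$, so it is closed as well. It contains $\cO(\Ombar)$, by Lemma~\ref{lem:smooth} and Hefer's division theorem on pseudoconvex domains. By Theorem~\ref{thm:merg} it contains $A(\Omega)$. Hence $f=Qf-(Q-1)f\in Y$ for every $f\in X$. Evaluation at $a$ identifies the constant term as $f(a)$.
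\end{proof}

\section{Reduction to the construction of a flat symbol} \label{sect:flat}

Proposition~\ref{prop:T} rests on the following statement, whose proof is deferred to Section~\ref{sect:ideal}.

\begin{prop} \label{prop:flat}
Every $p\in b\Omega$ has a neighborhood $U$ on which every moderate function has a lift that is flat on $U\cap b\Omega$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
If $\chi$ vanishes near $b\Omega$, take $Tf=\chi f-S(f\dbar\chi)$. All claims then follow from (F1) and Cauchy's estimates. By a partition of unity, we may thus assume that $\supp\chi\subset U\cap V$, with $U$ as in Proposition~\ref{prop:flat}.

Let $\sigma$ be a lift of $\chi$ that is flat on $U\cap b\Omega$, with exponent $A$. By (L2), it is supported in $\supp\chi$. Put $\gamma=1/(8A)$, and let $t_0>0$ be small. We make $\sigma$ depend on $t\in(0,t_0]$ by taking $r=2^{-j\gamma}$ for $2^{-j-1}<t\leq2^{-j}$. Then
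\begin{equation} \label{eq:sigma}
|\sigma_0-\chi|\lesssim t^\gamma,\qquad|\nabla^k\sigma_\alpha|\lesssim t^{-(k+|\alpha|+1)/8}.
\end{equation}
Moreover, for all $k$, $\alpha$ and $N$,
\begin{equation} \label{eq:Dsigma}
|\nabla^k(\cD\sigma)_\alpha|\lesssim t^N\qquad\text{where }\delta\leq t^{1/2}.
\end{equation}
To see this, expand to order $m$ at the nearest boundary point. The Taylor coefficients are negligible, and the remainder is $O(t^{m/2-(m+k+|\alpha|+2)/8})$, with $m$ arbitrary.

Fix $K=8n+16$. For $x\in\Ombar$ near $\supp\chi$, and $|\alpha|\leq K$, define
$$
F_\alpha(x,t)=\Big[\big(\partial_z-\xi(x)\partial_w\big)^\alpha\,\partial_w^{K-|\alpha|}f\Big](x-te).
$$
Here $\xi(x)$ is held constant while $f$ is differentiated. Since $f$ is holomorphic,
\begin{equation} \label{eq:dbarF}
\dbar_xF_\alpha=-\sum_j\alpha_j\,F_{\alpha-e_j}\,\dbar\xi_j ,
\end{equation}
where $e_j$ is the $j$-th unit vector. This is the rule by which $\cD$ acts on $y^\alpha$.

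Let $\ell=t+\delta(x)$, and consider the polydisc of points
$$
x-te+b_0e+\sum_{j=1}^{n-1}b_j\big(e_j-\xi_j(x)e\big),\qquad|b_0|\leq c\ell,\quad|b_j|\leq c\ell^{1/2}.
$$
We have $-\rho(x-te)\simeq\ell$, and $\partial\rho(x)$ annihilates $e_j-\xi_j(x)e$. So $\rho$ varies by $O(c\ell)$ on the polydisc. If $c$ and $t_0$ are small, the polydisc lies in $\Omega\cap V$, and $\delta\simeq\ell$ on it. Cauchy's estimates give, for $0\leq s\leq n$,
\begin{equation} \label{eq:F}
|\nabla_x^kF_\alpha|\lesssim(t+\delta)^{-K+|\alpha|/2-k-s}\,\|f\|_{(s)} .
\end{equation}
Indeed, a derivative in $x$ costs at most $\ell^{-1}$ if it falls on $f$, and at most $\ell^{-1/2}$ if it falls on $\xi$.

Now define two functions in $C^\infty(\Ombar)$, supported in $\supp\chi$:
$$
H_t=\frac{t^K}{(K-1)!}\sum_{|\alpha|\leq K}\sigma_\alpha F_\alpha,\qquad h_t=H_t-\frac{t^K}{(K-1)!}\,\chi F_0 .
$$
For $|\alpha|\geq1$ we have $|\sigma_\alpha|\lesssim t^{-|\alpha|/4}$, while $t^K(t+\delta)^{-K+|\alpha|/2}\leq t^{|\alpha|/2}$. So (\ref{eq:sigma}) and (\ref{eq:F}) yield
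\begin{equation} \label{eq:h}
|h_t|\lesssim t^\gamma(t+\delta)^{-s}\|f\|_{(s)},\qquad|\nabla h_t|\lesssim t^{\gamma-1}\|f\|_{(0)} .
\end{equation}
On the other hand, (\ref{eq:dbarF}) gives
$$
\dbar H_t=\frac{t^K}{(K-1)!}\Big(\sum_{|\alpha|<K}(\cD\sigma)_\alpha F_\alpha+\sum_{|\alpha|=K}\dbar\sigma_\alpha\,F_\alpha\Big).
$$
We estimate $k\leq n+2$ derivatives of this form, with $\|f\|_{(n)}=1$. The second sum contributes at most a constant times
$$
t^K\,t^{-(K+k+2)/8}\,t^{-K/2-k-n}\leq t^{3K/8-2k-n-1}\leq t .
$$
Where $\delta\geq t^{1/2}$, the first sum contributes $O(t^K\,t^{-(K+k+2)/8}\,t^{-(K+k+n)/2})$, which is no larger. Where $\delta\leq t^{1/2}$, it contributes $O(t)$ by (\ref{eq:Dsigma}). Thus
\begin{equation} \label{eq:H}
\|\dbar H_t\|_{C^{n+2}(\Ombar)}\lesssim t\,\|f\|_{(n)} .
\end{equation}

For $0<\varepsilon\leq t_0$ put
$$
f^\varepsilon(x)=\sum_{j<K}\frac{\varepsilon^j}{j!}\,(\partial_w^jf)(x-\varepsilon e),\qquad\text{so that}\qquad\frac{\partial f^\varepsilon}{\partial\varepsilon}=-\frac{\varepsilon^{K-1}}{(K-1)!}F_0(\cdot,\varepsilon).
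$$
Then the function
$$
u^\varepsilon:=\chi f^{t_0}+\int_\varepsilon^{t_0}H_t\,\frac{dt}{t}=\chi f^\varepsilon+\int_\varepsilon^{t_0}h_t\,\frac{dt}{t}
$$
belongs to $C^\infty(\Ombar)$. By (F1), $T^\varepsilon f:=u^\varepsilon-S\dbar u^\varepsilon$ belongs to $A^\infty(\Omega)$.

Let $\varepsilon\to0$. By (\ref{eq:H}), $\dbar u^\varepsilon$ is bounded by $C\|f\|_{(n)}$ in $C^{n+2}(\Ombar)$, and converges there to a closed form $\omega$. By (F1) and the Sobolev embedding, $S\dbar u^\varepsilon\to S\omega$ in $C^1(\Ombar)$, with the same bound. Also $\chi f^\varepsilon\to\chi f$ locally uniformly in $\Omega$. So by (\ref{eq:h}), $T^\varepsilon f$ converges locally uniformly to the holomorphic function
$$
Tf=\chi f+Rf,\qquad Rf=\int_0^{t_0}h_t\,\frac{dt}{t}-S\omega .
$$

By (\ref{eq:h}), $|h_t(x)-h_t(x')|\lesssim\min(t^\gamma,|x-x'|t^{\gamma-1})\|f\|_{(0)}$. Integrating against $dt/t$ proves (a). The inequality $t^\gamma(t+\delta)^{-s}\lesssim t^{\gamma/2}\delta^{-s'}$ proves (b). For (c), note that when $f$ is bounded, $T^\varepsilon f-\chi f^\varepsilon$ is bounded by $C\|f\|_{(0)}$ and tends to $Rf$ uniformly. Cauchy's estimates on discs of radius $c\varepsilon$ give $|\chi f^\varepsilon|\lesssim\|f\|_{(0)}$. Applied to $f-f(x)$, they also give $\chi f^\varepsilon\to\chi f$ uniformly when $f$ is uniformly continuous.
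\end{proof}

\section{Reduction to Kohn's algorithm} \label{sect:ideal}

Fix $p\in b\Omega$. We represent smooth germs at $p$ by functions in $C^\infty_c(\C^n)$, independent of $r$. Call such a germ $g$ \emph{admissible} if $p$ has a neighborhood $U$ on which every moderate function has a lift that is flat on
$$
\{x\in U\cap b\Omega\colon|g(x)|\geq r\}.
$$
This property survives when $U$ is shrunk, and we shrink $U$ below without comment. Also, the threshold $r$ may be replaced by $r^B$, for any $B\geq1$. Indeed, one reparametrizes the given function by $r'=r^B$, lifts it, and returns to the parameter $r$. Moderation, negligibility, (L1) and (L2) are all preserved.

Proposition~\ref{prop:flat} says that $1$ is admissible. To prove it we need a way of gluing lifts.

\begin{lem} \label{lem:glue}
Let $g$ be admissible, with neighborhood $U$, and let $E_r\subset U\cap b\Omega$. Suppose that a moderate function $\phi$ has a lift $\tilde\sigma$ that is flat on $E_r\cap\{|g|\leq r^B\}$, for some $B\geq1$. Then $\phi$ has a lift that is flat on $E_r$.
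\end{lem}

\begin{proof}
Let $\theta$ be a fixed smooth function of $|g|^2/r^{2B}$, equal to $0$ where $|g|\leq r^B/3$ and to $1$ where $|g|\geq2r^B/3$. It is moderate and bounded. Let $\Theta$ and $\Phi$ be lifts of $\theta$ and $\phi$ that are flat on $U\cap b\Omega\cap\{|g|\geq r^{B+1}\}$. Put
$$
\sigma=\Theta\Phi+(1-\Theta)\tilde\sigma .
$$
This symbol is moderate and satisfies (L2). It satisfies (L1) because $\Theta_0$ is bounded.

Let $r<1/3$, and consider a point of $E_r$. If $|g|<r^B/3$ there, then $\Theta=0$ nearby by (L2), so $\sigma=\tilde\sigma$ nearby. If $|g|>r^B$, then $\Theta=1$ and $\sigma=\Phi$ nearby. At the remaining points, $\Theta$, $\Phi$ and $\tilde\sigma$ are all flat, and $\cD$ is a derivation. So $\sigma$ is flat on $E_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $I$ be the set of admissible germs. By Theorem~\ref{thm:kohn}, it suffices to show that $I$ is a Kohn-closed ideal.

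Since $\rho$ vanishes on $b\Omega$, the lift $\sigma=\phi$ shows that $\rho\in I$. Suppose that $g\in I$ and $|h|^m\leq C|g|$ near $p$. Then $|h|\geq r$ implies $|g|\geq r^{m+1}$ for small $r$, so $h\in I$. This proves (K2), and shows that $I$ is stable under multiplication by smooth germs.

Let $g_1,g_2\in I$. For small $r$, the conditions $|g_1+g_2|\geq r$ and $|g_1|\leq r^2$ imply $|g_2|\geq r^2$. So we may apply Lemma~\ref{lem:glue} with $g=g_1$, $B=2$, and $\tilde\sigma$ provided by $g_2$. It shows that $g_1+g_2\in I$. Hence $I$ is an ideal.

Finally, let $G_1=\rho$ and let $G_2,\dots,G_n$ be as in (K3). Put $\Delta=\det(G_1,\dots,G_n)$. We may assume that the $G_i$ are distinct, since otherwise $\Delta=0$. Let $\Sigma=\{i\colon G_i\in I\}$. Then $g=\sum_{i\in\Sigma}|G_i|^2$ belongs to $I$. By Lemma~\ref{lem:telescope}, any moderate $\phi$ has a lift that is flat on $\{|\Delta|\geq r,\ g\leq r^{2B}\}$, for some $B$. By Lemma~\ref{lem:glue}, it has one that is flat on $U\cap b\Omega\cap\{|\Delta|\geq r\}$. The neighborhood $U$ does not depend on $\phi$. Thus $\Delta\in I$, which is (K3).
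\end{proof}

\section{Termination of Kohn's algorithm} \label{sect:kohn}

It remains to prove Theorem~\ref{thm:kohn}. We will work with formal power series over an ordered field $\F$. A \emph{formal submanifold} $M$ through $0$ is given by an ideal generated by series that vanish at $0$ and have independent differentials there. The quotient ring $\F[[M]]$ is again a power series ring. The inverse function theorem, and the calculus of vector fields and forms, are valid in this setting.

We need the formal version of Nagano's theorem (cf.\ \cite{BER}), and include a proof that works over $\F$.

\begin{lem} \label{lem:nagano}
Let $\mathfrak g$ be a Lie algebra over $\F$ of formal vector fields on $M$. There is a formal submanifold $O\subset M$ to which all elements of $\mathfrak g$ are tangent, such that $T_0O=\{X(0)\colon X\in\mathfrak g\}$.
\end{lem}

\begin{proof}
Choose $X_1,\dots,X_d\in\mathfrak g$ whose values at $0$ form a basis of $\{X(0)\colon X\in\mathfrak g\}$. The map
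$$
f\mapsto\big(e^{t_1X_1}\cdots e^{t_dX_d}f\big)(0)=\sum_\alpha\frac{t^\alpha}{\alpha!}(X^\alpha f)(0)
$$
is a ring homomorphism from $\F[[M]]$ to $\F[[t_1,\dots,t_d]]$. It is onto, because the $X_i(0)$ are independent. So its kernel defines a formal submanifold $O$ with the required tangent space.

By the Poincar\'e--Birkhoff--Witt theorem, any product $P$ of elements of $\mathfrak g$ is a linear combination of monomials $X^\alpha$ and of products whose leftmost factor vanishes at $0$. Hence the kernel consists of those $f$ with $(Pf)(0)=0$ for all such $P$, including $P=1$. This set is invariant under $\mathfrak g$, so $\mathfrak g$ is tangent to $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kohn}]
Suppose that $I$ is Kohn-closed and $1\notin I$. We will construct analytic discs that violate (F3).

\noindent\textbf{Step 1: Two maximal minors.} Let $k$ be the largest integer for which there are real $f_1,\dots,f_k\in I$ whose Jacobian matrix, in the $2n$ real coordinates, has a $k\times k$ minor $D_1\notin I$. We have $k\geq1$, since $\rho\in I$ and $d\rho(p)\neq0$. Fix such $f_i$ and $D_1$.

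For each of the $2n-k$ coordinates $\mu$ not used in $D_1$, let $V_\mu f$ be the minor obtained by bordering $D_1$ with the row $df$ and the column $\mu$. Then $V_\mu$ is a real vector field that annihilates $f_1,\dots,f_k$. These fields are independent where $D_1\neq0$. The maximality of $k$, applied to real and imaginary parts, shows that
\begin{equation} \label{eq:invariant}
V_\mu I\subset I .
\end{equation}

Next, let $\mathsf J$ be the matrix with $n$ columns and with rows
$$
\dbar\rho,\quad\dbar\xi_1,\dots,\dbar\xi_{n-1},\quad\dbar f_1,\dots,\dbar f_k .
$$
Among its minors $D_2$ that involve the first row and satisfy $D_1D_2\notin I$, choose one of the largest size $l$. Such minors exist, since $\rho_{\bar w}$ is a unit. By (K3), $l<n$. If $D'$ is any minor of size $l+1$ that borders $D_2$, then $D_1D'\in I$.

\noindent\textbf{Step 2: An approximate zero of $I$.} Apply all finite products of the $V_\mu$, including the empty one, to $\rho$, to $f_1,\dots,f_k$, and to the functions $D_1D'$. List the results as $g_1,g_2,\dots$. They all belong to $I$, by (\ref{eq:invariant}).

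Put $D=D_1D_2$. Since $D\notin I$, (K2) shows that the inequality
$$
|D|^{2\nu}\leq\nu^{2\nu}\sum_{i\leq\nu}|g_i|^2
$$
fails at some point $a_\nu$ with $|a_\nu-p|<1/\nu$. Let $r_\nu=|D(a_\nu)|/\nu$. Then
\begin{equation} \label{eq:approx}
0<r_\nu\to0,\qquad|D(a_\nu)|\geq r_\nu,\qquad|g_i(a_\nu)|\leq r_\nu^{\nu}\quad\text{for }i\leq\nu .
\end{equation}

Fix a free ultrafilter on $\mathbb N$. From now on, inequalities are to hold for a set of $\nu$ in the ultrafilter, and limits are taken along it. Consider the ring of real sequences with $|c_\nu|\leq r_\nu^{-A}$ for some $A$. Call a sequence \emph{null} if $|c_\nu|\leq r_\nu^A$ for every $A$. A sequence in the ring that is not null satisfies $|c_\nu|>r_\nu^A$ for some $A$. So the quotient of the ring by the null sequences is an ordered field $\F$. Put $\K=\F[i]$.

Taking Taylor coefficients at the points $a_\nu$ sends each smooth germ to a series in $\K[[x,\bar x]]$, which we denote by the same letter. This map respects sums, products, derivatives and conjugation. By (\ref{eq:approx}), $g_i(0)=0$ for all $i$, while $D_1$ and $D_2$ become units.

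Therefore the equations $f_1=\dots=f_k=0$ define a formal submanifold $M$, and the $V_\mu$ form a frame on it. A series whose iterated derivatives along this frame all vanish at $0$ is zero on $M$. So $\rho$ and all the minors $D'$ vanish on $M$. It follows that $\mathsf J$ has constant rank $l$ on $M$. That is, there are $c=n-l\geq1$ vector fields $\Lbar_1,\dots,\Lbar_c$ of type $(0,1)$, with coefficients in $\K[[M]]$, such that
\begin{equation} \label{eq:null}
\Lbar_i\rho=\Lbar_i\xi_j=\Lbar_if_m=0\quad\text{on }M\quad\text{for all }i,j,m,
\end{equation}
and whose values at $0$ form a basis of $\ker\mathsf J(0)$. These fields and their conjugates $L_i$ are tangent to $M$.

\noindent\textbf{Step 3: A complex tangential orbit.} Pull the form $\vartheta$ back to $M$. Let $\mathfrak h$ be the set of complex vector fields $X$ on $M$ such that $\vartheta(X)=0$ and $\Lie_X\vartheta$ is a multiple of $\vartheta$. It is a Lie algebra, since $\vartheta([X,Y])=X(\vartheta(Y))-(\Lie_X\vartheta)(Y)$. On $M$ we have $0=d\rho=\rho_w\vartheta+\rho_{\bar w}\bar\vartheta$, so $\mathfrak h$ is stable under conjugation. It contains each $\Lbar_i$, because $\vartheta(\Lbar_i)=0$ and, by (\ref{eq:null}),
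$$
\Lie_{\Lbar_i}\vartheta=\sum_j(\Lbar_i\xi_j)\,dz_j=0 .
$$
Thus $\mathfrak h$ contains the Lie algebra $\mathfrak g$ generated by the real and imaginary parts of the $L_i$. Let $O$ be the submanifold given by Lemma~\ref{lem:nagano}. It has a frame consisting of elements of $\mathfrak g$. Hence
\begin{equation} \label{eq:tangential}
\text{$\rho$ and $\partial\rho$ both pull back to zero on $O$.}
\end{equation}

We claim that $L_1(0),\dots,L_c(0)$ span the space of all $(1,0)$ vectors tangent to $O$ at $0$. Let $v$ be such a vector. By (\ref{eq:tangential}) and its exterior derivative, $\partial\rho(v)=0$ and $\cL_\rho(v)=0$. Now apply (\ref{eq:levi}) at the points $a_\nu$, and recall that $\rho(a_\nu)$ is null. This shows that $\cL_\rho$ is positive semi-definite, over $\K$, on the kernel of $\partial\rho$ at $0$. So $v$ is in the null space of the Levi form, and (\ref{eq:ddbar}) gives $\bar v\xi_j=0$ for all $j$. Also $\bar v\rho=\bar vf_m=0$, since $O\subset M$. Thus $\bar v\in\ker\mathsf J(0)$, which proves the claim.

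\noindent\textbf{Step 4: A formal disc attached to $O$.} By the claim, we can choose $\K$-linear coordinates $(x',x'',x''')$, with $x'\in\K^c$, such that $T_0O=\{\im x''=0,\ x'''=0\}$. On $O$ we then have
$$
\im x''=h(x',\bar x',\re x''),
$$
where $h$ is real and vanishes to second order.

The functions $x',\bar x',x''$ are formal coordinates for $\K[[O]]$. The fields $\Lbar_i$ annihilate $x'$ and $x''$, and are independent at $0$. So, in these coordinates, they generate the same module as the fields $\partial/\partial\bar x_j'$. They also annihilate $x'''$. Hence $x'''=\Psi(x',x'')$ on $O$, for a holomorphic series $\Psi$ vanishing to second order. These two sets of equations define $O$.

We now solve Bishop's equation \cite{Bi} formally. Let $\tau$ be a real formal parameter, and put
$$
x'=(\tau\zeta,0,\dots,0),\qquad x''=\sum_{j\geq2}\tau^jP_j(\zeta),\qquad x'''=\Psi(x',x''),
$$
where the $P_j$ are polynomials over $\K$. On the circle, that is, after setting $\bar\zeta=1/\zeta$, the coefficient of $\tau^j$ in $h(x',\bar x',\re x'')$ is a real trigonometric polynomial. It depends only on the $P_i$ with $i<j$. We choose $P_j$ recursively so that $\im P_j$ equals this coefficient on the circle.

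Returning to the original coordinates, we obtain a series $\Gamma=\sum_{j\geq1}\tau^j\Gamma_j(\zeta)$, with $\Gamma_j\in\K[\zeta]^n$ and $\Gamma_1'(0)\neq0$, which maps the circle into $O$. Write $\rho\circ\Gamma=\sum_{j\geq0}\tau^ju_j(\zeta,\bar\zeta)$. By (\ref{eq:tangential}),
\begin{equation} \label{eq:cauchydata}
u_j=\partial_\zeta u_j=0\quad\text{on the circle, for all }j.
\end{equation}

\noindent\textbf{Step 5: Actual discs.} Fix an integer $m>2/\varepsilon_0$, with $\varepsilon_0$ as in (F3). Represent the coefficients of $\Gamma_1,\dots,\Gamma_m$ by sequences, and define the polynomial maps
$$
\Gamma^\nu(\zeta)=a_\nu+\sum_{j=1}^m\tau_\nu^j\,\Gamma_{j,\nu}(\zeta),\qquad\tau_\nu=r_\nu^B .
$$
Only finitely many coefficients are involved, and each is bounded by a fixed power of $1/r_\nu$. So if $B$ is large enough, then $\Gamma^\nu\to p$ in $C^2(\overline{\mathbb D})$ and $|(\Gamma^\nu)'(0)|\geq\tau_\nu^2$. Also, by Taylor's theorem,
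$$
\rho\circ\Gamma^\nu=q_\nu+O(\tau_\nu^m)\quad\text{in }C^2(\overline{\mathbb D}),\qquad q_\nu=\sum_{j=0}^m\tau_\nu^j\,u_{j,\nu}.
$$
Here $u_{j,\nu}$ represents $u_j$, so $q_\nu$ is a real polynomial whose degree is bounded independently of $\nu$. By (\ref{eq:cauchydata}), the suprema of $|q_\nu|$ and $|\nabla q_\nu|$ over the unit circle form null sequences.

We claim that $\|q_\nu\|=O(\tau_\nu^m)$, where $\|\cdot\|$ is the norm of $C^2(\overline{\mathbb D})$. Suppose not. Then $\|q_\nu\|/\tau_\nu^m\to\infty$. Since the $q_\nu$ lie in a finite-dimensional space, $(\rho\circ\Gamma^\nu)/\|q_\nu\|$ converges in $C^2(\overline{\mathbb D})$ to a real polynomial $q\neq0$. Both $q$ and $\nabla q$ vanish on the unit circle. By (\ref{eq:levi}),
$$
\partial_\zeta\partial_{\bar\zeta}(\rho\circ\Gamma^\nu)\geq-C_0\,|(\Gamma^\nu)'|\,\Big(|\partial_\zeta(\rho\circ\Gamma^\nu)|+|\rho\circ\Gamma^\nu|\,|(\Gamma^\nu)'|\Big).
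$$
As $(\Gamma^\nu)'\to0$, the limit $q$ is subharmonic in $\mathbb D$. By Green's formula, its Laplacian has integral zero. So $q$ is harmonic with zero boundary values, and hence $q=0$. This contradiction proves the claim.

We conclude that $|\rho\circ\Gamma^\nu|\lesssim\tau_\nu^m$ on $\overline{\mathbb D}$. For a large constant $C$, the disc $\Gamma^\nu-C\tau_\nu^me$ therefore lies in $\Omega$, and its center is within $O(\tau_\nu^m)$ of $b\Omega$. Now (F3) gives
$$
\tau_\nu^2\leq|(\Gamma^\nu)'(0)|\lesssim\tau_\nu^{m\varepsilon_0}.
$$
This is impossible, since $m\varepsilon_0>2$ and $\tau_\nu\to0$. Hence $1\in I$. This proves Theorem~\ref{thm:kohn}, and with it Theorems~\ref{thm:merg} and~\ref{thm:gleason}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} U. Backlund and A. F\"allstr\"om, \emph{Counterexamples to the Gleason problem}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998), 595--603.

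\bibitem{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Dynamics of the Segre varieties of a real submanifold in complex space}, J. Algebraic Geom. \textbf{12} (2003), 81--106.

\bibitem{BR} F. Beatrous and R. M. Range, \emph{On holomorphic approximation in weakly pseudoconvex domains}, Pacific J. Math. \textbf{89} (1980), 249--255.

\bibitem{Bi} E. Bishop, \emph{Differentiable manifolds in complex Euclidean space}, Duke Math. J. \textbf{32} (1965), 1--21.

\bibitem{Ca84} D. Catlin, \emph{Global regularity of the $\dbar$-Neumann problem}, Proc. Sympos. Pure Math. \textbf{41} (1984), 39--49.

\bibitem{Ca87} D. Catlin, \emph{Subelliptic estimates for the $\dbar$-Neumann problem on pseudoconvex domains}, Ann. of Math. (2) \textbf{126} (1987), 131--191.

\bibitem{Cho92} S. Cho, \emph{A lower bound on the Kobayashi metric near a point of finite type in $\C^n$}, J. Geom. Anal. \textbf{2} (1992), 317--325.

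\bibitem{Cho98} S. Cho, \emph{On the Mergelyan approximation property on pseudoconvex domains in $\C^n$}, Proc. Amer. Math. Soc. \textbf{126} (1998), 2285--2289.

\bibitem{CG} B. J. Cole and T. W. Gamelin, \emph{Tight uniform algebras and algebras of analytic functions}, J. Funct. Anal. \textbf{46} (1982), 158--220.

\bibitem{DA} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. (2) \textbf{115} (1982), 615--637.

\bibitem{DFF} K. Diederich, B. Fischer and J. E. Forn{\ae}ss, \emph{H\"older estimates on convex domains of finite type}, Math. Z. \textbf{232} (1999), 43--61.

\bibitem{DF77} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{DF78} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. (2) \textbf{107} (1978), 371--384.

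\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\dbar$-solvability on pseudoconvex domains of finite type}, preprint (2026), arXiv:2611.03127.

\bibitem{FK} C. L. Fefferman and J. J. Kohn, \emph{H\"older estimates on domains of complex dimension two and on three-dimensional CR manifolds}, Adv. Math. \textbf{69} (1988), 223--303.

\bibitem{FFW} J. E. Forn{\ae}ss, F. Forstneri\v{c} and E. F. Wold, \emph{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan}, Advancements in complex analysis, Springer, 2020, 133--192.

\bibitem{FN} J. E. Forn{\ae}ss and A. Nagel, \emph{The Mergelyan property for weakly pseudoconvex domains}, Manuscripta Math. \textbf{22} (1977), 199--208.

\bibitem{FO} J. E. Forn{\ae}ss and N. {\O}vrelid, \emph{Finitely generated ideals in $A(\Omega)$}, Ann. Inst. Fourier \textbf{33} (1983), no. 2, 77--85.

\bibitem{Gl} A. M. Gleason, \emph{Finitely generated ideals in Banach algebras}, J. Math. Mech. \textbf{13} (1964), 125--132.

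\bibitem{HW} L. H\"ormander and J. Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. \textbf{23} (1968), 5--21.

\bibitem{HY} C.-Y. Hsiao and P.-L. Yung, \emph{Solution of the tangential Kohn Laplacian on a class of non-compact CR manifolds}, arXiv preprint (2018).

\bibitem{KeN} N. Kerzman and A. Nagel, \emph{Finitely generated ideals in certain function algebras}, J. Funct. Anal. \textbf{7} (1971), 212--215.

\bibitem{Ko} J. J. Kohn, \emph{Subellipticity of the $\dbar$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979), 79--122.

\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem{LW} O. Lemmers and J. Wiegerinck, \emph{Solving the Gleason problem on linearly convex domains}, Math. Z. \textbf{240} (2002), 823--834.

\bibitem{LR} A. H. Lightstone and A. Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, 1975.

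\bibitem{Ni} A. C. Nicoara, \emph{Direct proof of termination of the Kohn algorithm in the real-analytic case}, Pure Appl. Math. Q. \textbf{18} (2022), 719--761.

\bibitem{No} A. Noell, \emph{The Gleason problem for domains of finite type}, Complex Variables Theory Appl. \textbf{4} (1985), 233--241.

\bibitem{Ov} N. {\O}vrelid, \emph{Generators of the maximal ideals of $A(\overline D)$}, Pacific J. Math. \textbf{39} (1971), 219--223.

\bibitem{Ru} W. Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem{Si} N. Sibony, \emph{Une classe de domaines pseudoconvexes}, Duke Math. J. \textbf{55} (1987), 299--319.

\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque \textbf{95} (1982).

\bibitem{St} E. M. Stein, \emph{Singular integrals and estimates for the Cauchy--Riemann equations}, Bull. Amer. Math. Soc. \textbf{79} (1973), 440--445.

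\bibitem{We} S. M. Webster, \emph{On the reflection principle in several complex variables}, Proc. Amer. Math. Soc. \textbf{71} (1978), 26--28.

\bibitem{Za} D. Zaitsev, \emph{Tower multitype and global regularity of the $\dbar$-Neumann problem}, arXiv preprint (2024).

\end{thebibliography}
\end{document}
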